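\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coroll}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\w}{\mathfrak w}
\newcommand{\B}{\mathsf B}
\newcommand{\Cl}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title[A critical H\"older exponent for intrinsic gradients]{A critical H\"older exponent for distributional intrinsic gradients in Carnot groups and for scalar conservation laws}
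\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study distributional solutions of the system $D^\varphi\varphi=\omega$ for intrinsic graphs of codimension one. We prove that there is a number $\alpha_*$, with $0<\alpha_*<1/4$, such that all $C^\alpha$ solutions in the Engel group are broad* if and only if $\alpha>\alpha_*$. The same number is the exact threshold for entropy conservation in the class of scalar conservation laws in two space dimensions. It lies strictly below both Onsager's exponent $1/3$ and the exponent $1/4$ predicted by scaling. We characterize $\alpha_*$ by a Liouville property, but we do not compute it.

In every Carnot group, and for every smooth flux in every dimension, the condition $\alpha>\max\{\alpha_*,1/5\}$ is sufficient.

The positivity of $\alpha_*$ comes from a scale-invariant convex integration scheme. As a by-product, the two-dimensional Burgers equation has infinitely many global H\"older continuous weak solutions for every bounded $C^1$ datum with bounded gradient.
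\end{abstract}

\maketitle
\tableofcontents

\section{Notation}

\begin{tabular}{c p{0.72\textwidth}}
$\W,\ \w$ & A nilpotent Lie group and its Lie algebra. See Section \ref{sub:balance}.\\
$D^\varphi_Y$ & Projected vector field. See Example \ref{exa:graphs}.\\
$E(v)$ & The Engel flux $(v,v^2/2,v^3/6)$.\\
$m_v$ & Entropy production at level $v$. See \eqref{eq:mv}.\\
$M_{v,a,\tau}$, $Q$ & Adapted linear map and unit cube. See \eqref{eq:M}.\\
$T(z,a)$, $(P_\beta)$ & Oscillation time and its lower bound. See Definition \ref{def:P}.\\
$\B(p,r,\tau)$, $\Cl(\beta,\beta')$ & Model boxes and classes of entire solutions. See Definition \ref{def:class}.\\
$\beta_*,\ \alpha_*$ & Critical exponents. See Definition \ref{def:critical}.\\
$N_a$, $A_{c,a}$, $L_{c,a}$ & Coordinates near the flux curve. See Section \ref{sub:coord}.\\
\end{tabular}

\section{Introduction}

\subsection{A short history of the system $D^\varphi\varphi=\omega$}

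Let $\G=\W\cdot\LL$ be a splitting of a Carnot group into complementary homogeneous subgroups, with $\LL=\exp(\R X_1)$ one-dimensional. A continuous real function $\varphi$ on an open subset of $\W$ has an intrinsic graph $\{z\cdot\exp(\varphi(z)X_1)\}$. Since the work \cite{ASCV06}, the regularity of this graph has been studied through a nonlinear first-order system $D^\varphi\varphi=\omega$, with one equation for each horizontal direction of $\W$. The system can be read along characteristic curves, which gives the \emph{broad*} solutions, or in the sense of distributions.

In step $2$, for continuous $\omega$, the two readings agree and characterize the $C^1_{\rm H}$-regular graphs. See \cite{BSC10a,BSC10b} for Heisenberg groups and \cite{ADDL24,ADD20} for the general case. In arbitrary step, Antonelli, Di Donato, Don and Le Donne \cite{ADDL24} characterized uniform intrinsic differentiability by the broad* condition together with a vertical H\"older condition. They also showed that it implies the distributional equation, and they asked whether a distributional solution with continuous datum must be broad*. The paper \cite{ADD20} settles step $2$ and leaves higher step open.

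\medskip
\noindent\textbf{The Engel group and conservation laws}. The first case to consider is the Engel group $\E$, with relations $[X_1,X_2]=X_3$ and $[X_1,X_3]=X_4$. We always split it by $\LL_\E=\exp(\R X_1)$ and $\W_\E=\exp(\mathrm{span}\{X_2,X_3,X_4\})\equiv\R^3$. With $u=\varphi$ and $\omega=0$, the system is then the two-dimensional Burgers equation
\begin{equation}\label{eq:burgers}
\partial_tu+\partial_x\frac{u^2}2+\partial_y\frac{u^3}6=0 .
\end{equation}
The question above is thus part of a basic question on scalar conservation laws
\begin{equation}\label{eq:cl}
\partial_tu+\dv_xf(u)=0,\qquad f\in C^\infty(\R;\R^d):
\end{equation}
how much regularity forces a weak solution to obey the chain rule?

For $d=1$ continuity suffices, by \cite{Daf06,ABC16}. For $d\ge2$, continuous solutions are understood when an entropy condition is assumed from the start, see \cite{Sil19,ACCM25}. For weak solutions, the commutator estimate of \cite{CET94} gives the chain rule in $C^\alpha$ for $\alpha>1/3$, see \cite{GMS18}. For the incompressible Euler equations this exponent is sharp \cite{Ise18}. In the opposite direction, the closest published work we know is \cite{CVY24}, where non-unique continuous solutions are constructed for some $2\times2$ systems in one space dimension.

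\subsection{Main theorems}

\textbf{Definitions \& statements}. H\"older classes are meant in exponential coordinates. We recall the following notion; see Definition \ref{def:sol} for broad* solutions.

\begin{defi}[Isentropic solution]
A continuous weak solution $u$ of \eqref{eq:cl} is \emph{isentropic} if, for every $v\in\R$,
\[
\partial_t(u-v)_++\dv_x\big[(f(u)-f(v))\one_{\{u>v\}}\big]=0 .
\]
\end{defi}

Our first result shows that there is a sharp threshold, and locates it strictly between $0$ and $1/4$.

\begin{theorem}\label{thm:A}
There is a number $\alpha_*\in(0,1/4)$ such that, for $\alpha\in(0,1]$, the following facts are equivalent.
\begin{itemize}
\item[(a)] $\alpha>\alpha_*$.
\item[(b)] On every open subset of $\W_\E$, every $C^\alpha_\loc$ distributional solution of $D^\varphi\varphi=\omega$, with $\omega$ continuous, is a broad* solution.
\item[(c)] For every $f\in C^\infty(\R;\R^2)$, every $C^\alpha_\loc$ weak solution of \eqref{eq:cl} on an open subset of $\R^{1+2}$ is isentropic.
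\item[(d)] Every weak solution $u\in C^\alpha_\loc(\R^3)$ of \eqref{eq:burgers} is constant.
\end{itemize}
\end{theorem}

The second result holds in all groups and all dimensions, with an exponent that does not depend on them.

\begin{theorem}\label{thm:B}
Let $\alpha>\max\{\alpha_*,1/5\}$. This includes $\alpha=1/4$ and some smaller exponents.
\begin{itemize}
\item[(a)] In every Carnot group, and for every splitting with $\LL$ one-dimensional, every $C^\alpha_\loc$ distributional solution of $D^\varphi\varphi=\omega$, with $\omega$ continuous, is a broad* solution.
\item[(b)] For every $d$ and every $f\in C^\infty(\R;\R^d)$, every $C^\alpha_\loc$ weak solution of \eqref{eq:cl} is isentropic.
\end{itemize}
\end{theorem}

The third result describes what happens for small exponents. Its item (a) gives a negative answer to the question of \cite{ADDL24}, even among H\"older functions.

\begin{theorem}\label{thm:C}
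There is an absolute constant $\alpha_0>0$ for which the following facts hold.
\begin{itemize}
\item[(a)] Assume that a Carnot homomorphism maps $\G$ onto $\E$, $\W$ onto $\W_\E$, and $\LL$ onto $\LL_\E$. Then $D^\varphi\varphi=0$ has a distributional solution $\varphi\in C^{\alpha_0}(\W)$ that is a broad* solution on no nonempty open set. For $\G=\E$, this function is nowhere intrinsically differentiable.
\item[(b)] For every bounded $u_0\in C^1(\R^2)$ with bounded gradient, equation \eqref{eq:burgers} has infinitely many bounded weak solutions in $C^{\alpha_0}([0,\infty)\times\R^2)$ with $u(0,\cdot)=u_0$.
\item[(c)] If $f''(v_0)$ and $f'''(v_0)$ are linearly independent, then \eqref{eq:cl} has infinitely many bounded weak solutions in $C^{\alpha_0}([0,\infty)\times\R^d)$ with constant initial datum $v_0$.
\end{itemize}
\end{theorem}

\textbf{Comments on the statements}. The hypothesis of Theorem \ref{thm:C}(a) holds for every splitting, with $\LL$ one-dimensional, of a free Carnot group of step at least $3$. Indeed, one can send $X_1$ to $X_1$, one horizontal generator of $\W$ to $X_2$, and the others to $0$. Item (b) shows that in two space dimensions a weak solution is never forced to develop a shock.

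We explain the role of the exponent $1/4$ in Theorem \ref{thm:A}. Equation \eqref{eq:burgers} has a two-parameter scaling, used for instance in \cite{Sil19}. Under it, an oscillation of amplitude $a$ and duration $\tau$ occupies a box of sides $\tau$, $a\tau$, $a^2\tau$, and produces entropy at a rate of order $a^2/\tau$. This rate is of order one when $\tau=a^2$, that is, when the shortest side is $a^4$. Dimensional analysis therefore predicts the threshold $1/4$, just as it predicts $1/3$ for the Euler equations.

\textbf{This prediction is wrong.} At the exponent $1/4$ the entropy production is a bounded function. If it did not vanish, a blow-up would give an indicator function solving a Kolmogorov equation, which an energy estimate excludes. Compactness then moves the threshold strictly below $1/4$. We use the kinetic formulation of \cite{LPT94}, and we derive estimates from Liouville theorems in the manner of \cite{Sim97}.

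Theorem \ref{thm:C} rests on convex integration \cite{Nas54,Gro86}, with mollified coefficients as in \cite{CDS12}. Second-harmonic correctors and phases localized in the state variable also appear in \cite{CVY24}. The specific point here is a tube near the flux curve whose boundary is saddle-shaped wherever it has to move inwards. Each stage of the construction is the same up to a symmetry of \eqref{eq:burgers}, and this is what yields a positive H\"older exponent.

\medskip
\textbf{What remains open}. We do not know the numerical value of $\alpha_*$, nor whether $\alpha_0$ can be taken equal to $\alpha_*$. Theorem \ref{thm:A}(c) is sharp for the class of all fluxes, and for \eqref{eq:burgers}. For another flux $f\colon\R\to\R^2$ with $f''\wedge f'''\not\equiv0$, we only show that its own threshold lies in $[\alpha_0,\alpha_*]$.

\subsection{Structure of the paper}
In Section \ref{sec:prel} we write intrinsic gradients and conservation laws in a common form.

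\noindent In Section \ref{sec:boxes} we introduce boxes adapted to the flux and estimate the entropy production.

\noindent In Section \ref{sec:critical} we define $\alpha_*$, show that $\alpha_*<1/4$, and prove rigidity above it.

\noindent In Section \ref{sec:construction}, which is independent of the previous two, we construct H\"older solutions.

\noindent In Section \ref{sec:proofs} we deduce the main theorems and give two applications.

\section{Preliminaries}\label{sec:prel}

\subsection{Balance laws on nilpotent groups}\label{sub:balance}
Let $\W$ be a connected and simply connected nilpotent Lie group. We identify its Lie algebra $\w$ with the left-invariant vector fields. We fix a Euclidean norm on $\w$, the associated left-invariant Riemannian distance, and a Haar measure, which is bi-invariant. If $U=\sum_iU^iY_i$, with $U^i\in L^1_\loc$ and $Y_i\in\w$, we write $\dv U\coloneqq\sum_iY_iU^i$ in the sense of distributions.

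Given an open set $\Omega\subseteq\W$, a map $F\in C^\infty(\R;\w)$ and $\omega\in C(\Omega)$, we consider continuous distributional solutions of
\begin{equation}\label{eq:bal}
\dv F(u)=\omega\qquad\text{in }\Omega .
\end{equation}
For $v\in\R$ we define the distribution
\begin{equation}\label{eq:mv}
m_v\coloneqq\dv\big[(F(u)-F(v))\one_{\{u>v\}}\big]-\omega\one_{\{u>v\}} .
\end{equation}
It is supported in $\{u=v\}$ and depends right-continuously on $v$. We write $m$ for the resulting distribution on $\Omega\times\R$. Set $\chi(z,v)\coloneqq\one_{\{u(z)>v\}}$. Differentiating \eqref{eq:mv} in $v$ gives
\begin{equation}\label{eq:kinetic}
F'(v)\chi+\omega\,\partial_v\chi=-\partial_vm ,
\end{equation}
where $F'(v)$ acts as a vector field in the variable $z$.

\begin{defi}[Isentropic and broad* solutions]\label{def:sol}
A solution of \eqref{eq:bal} is \emph{isentropic} if $m_v=0$ for all $v$. It is \emph{broad*} if every point of $\Omega$ has a neighborhood $\Omega_0$ and a time $T_0>0$ with the following property. For every $z\in\Omega_0$ there is a $C^1$ curve $\gamma\colon[-T_0,T_0]\to\Omega$ such that
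\[
\gamma(0)=z,\qquad\gamma'=F'(u\circ\gamma),\qquad(u\circ\gamma)'=\omega\circ\gamma .
\]
\end{defi}

\begin{exa}[Graphs and conservation laws]\label{exa:graphs}
Equation \eqref{eq:cl} is the case $\W=\R^{1+d}$, $F(v)=(v,f(v))$, $\omega=0$.

Let now $\G=\W\cdot\exp(\R X_1)$, and let $Y\in\w$ be horizontal. The projected vector field $D^\varphi_Y$ of \cite{ADDL24} coincides at $z$ with the left-invariant field $\Ad_{\exp(\varphi(z)X_1)}Y$. Hence the distribution $D^\varphi_Y\varphi$ is $\dv F_Y(\varphi)$, where
\[
F_Y(v)\coloneqq\int_0^v\Ad_{\exp(rX_1)}Y\,dr .
\]
The system $D^\varphi\varphi=\omega$ holds in the broad* sense when each of the equations $\dv F_Y(\varphi)=\omega(Y)$ does. In the Engel group $F_{X_2}=E$.
\end{exa}

\subsection{Characteristics}

\begin{lem}\label{lem:broad}
Every isentropic solution of \eqref{eq:bal} is broad*.
\end{lem}

\begin{proof}
For $c\in\R$ consider the smooth divergence-free field $Z_c\coloneqq F'(v)+c\,\partial_v$ on $\W\times\R$. By \eqref{eq:kinetic} we have $Z_c\chi=(c-\omega)\partial_v\chi$, and $\partial_v\chi\le0$. On an open set where $c\le\omega$, the function $\chi$ is thus nondecreasing along the flow of $Z_c$. Since $u$ is continuous, the forward flow preserves $\{v\le u\}$ there. In the same way it preserves $\{v\ge u\}$ where $c\ge\omega$.

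Work in a compact neighborhood of a given point, and fix a small time step $h$. Start from $(z,u(z))$, and let $c_-\le c_+$ be the infimum and the supremum of $\omega$ on the ball of center $z$ and radius $Ch$, with $C$ large. After time $h$, the flow of $Z_{c_-}$ is in $\{v\le u\}$ and that of $Z_{c_+}$ is in $\{v\ge u\}$. Hence, for some $c\in[c_-,c_+]$, the flow of $Z_c$ is back on the graph of $u$ at time $h$.

Repeating this step we obtain equi-Lipschitz curves $(\gamma_h,v_h)$, defined for a time that is locally uniform in $z$. They satisfy $\gamma_h'=F'(v_h)$, they meet the graph of $u$ at all multiples of $h$, and $v_h'-\omega\circ\gamma_h\to0$ uniformly. A uniform limit as $h\to0$ gives the required curve for positive times. For negative times replace $(F,\omega)$ by $(-F,-\omega)$.
\end{proof}

\begin{lem}\label{lem:half}
Let $\W=\R^3$ and $\omega=0$. Let $u$ be a broad* solution, and assume that $F',F'',F'''$ are linearly independent at every value of $u$. Then $u\in C^{1/2}_\loc(\Omega)$. If $\Omega=\R^3$, then $u$ is constant.
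\end{lem}

\begin{proof}
On a segment in $\Omega$ with direction $F'(v)$, the set $\{u=v\}$ is closed, and it is open by the broad* property. So $u-v$ has constant sign on such a segment.

Given $z$ and a small $a>0$, let $v_i\coloneqq u(z)-ia/3$ for $i=1,2,3$. Following three segments in turn, we get $u>u(z)-a$ on the set $\{z+\sum_it_iF'(v_i):|t_i|\le\delta\}$, provided it is contained in $\Omega$. By Taylor expansion, this set contains the ball of center $z$ and radius $c\delta a^2$. The upper bound is symmetric, and the first claim follows. If $\Omega=\R^3$, let $\delta\to\infty$ and then $a\to0$.
\end{proof}

\begin{theorem}[Dafermos \cite{Daf06}]\label{thm:daf}
Let $d=1$ and $f''\neq0$. Every continuous weak solution of \eqref{eq:cl} is isentropic and is constant along characteristics.
\end{theorem}

In particular, a continuous solution of $\partial_tw+\partial_x(w^2/2)=0$ on all of $\R^2$ is constant, because two lines with different slopes meet.

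\section{Boxes adapted to the flux}\label{sec:boxes}

In this section $u$ is a solution of \eqref{eq:bal} and $\mu\in(2,3)$ is a parameter. In Section \ref{sub:rescale} we show that, on suitable boxes, \eqref{eq:bal} is a perturbation of \eqref{eq:burgers}. The boxes are parametrized with redundant variables, so that no nondegeneracy of $F$ is needed. In Section \ref{sub:production} we bound the entropy production by the oscillation of $u$ on these boxes.

\subsection{Definition and rescaling}\label{sub:rescale}
We write $\zeta=(t,x,y,e)\in\R^3\times\w$, and we let $Q\coloneqq\{|t|,|x|,|y|,|e|\le1\}$. For $v\in\R$, $a>0$ and $\tau>0$ we define the surjective linear map
\begin{equation}\label{eq:M}
M_{v,a,\tau}\zeta\coloneqq\tau\big(tF'(v)+axF''(v)+a^2yF'''(v)+a^\mu e\big).
\end{equation}

\begin{lem}\label{lem:rescale}
Let $v$ range in a compact interval, let $a\le1$, and assume $\eps\coloneqq\tau a^{1-\mu}\le1$. Write $M\coloneqq M_{v,a,\tau}$ and $\Phi(\zeta)\coloneqq z\cdot\exp(M\zeta)$. The following facts hold, uniformly for $\zeta,\xi,p,r$ in bounded sets.
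\begin{itemize}
\item[(a)] $\Phi(\zeta)^{-1}\Phi(\zeta+\xi)=\exp M\big(\xi+(0,O(\eps))\big)$, where the error is in the variable $e$.
\item[(b)] There are smooth vector fields $Z_i=\partial_{\zeta_i}+O(\eps)$, with the error measured in $C^1$, such that $(\dv M\hat U)\circ\Phi=\sum_iZ_i(\hat U^i\circ\Phi)$ for every continuous map $\hat U$ with values in $\R^3\times\w$.
\item[(c)] $F(v+ap)-F(v)=\frac a\tau M\big(E(p),O(a^{3-\mu})\big)$.
\item[(d)] For $|t|,|x|,|y|\le1$, with an error that does not depend on $e$,
\[
M_{v+ap,ra,\tau}\zeta=M\big(tE'(p)+rxE''(p)+r^2yE'''(p),\ r^\mu e+O(a^{3-\mu})\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
We have $M\zeta=\tau tF'(v)+O(a\tau)$. Hence every iterated bracket of $M\zeta$ and $M\xi$ is a polynomial in $(\zeta,\xi)$ with coefficients $O(a\tau^2)$, and so has the form $M(0,O(\eps))$. Item (a) now follows from the Baker--Campbell--Hausdorff formula.

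The same formula shows that, in exponential coordinates, the left-invariant field $M\xi$ at the point $M\zeta$ equals $M\xi$ plus such brackets. So $M\xi$ is $\Phi$-related to a field $\xi+O(\eps)$. This proves (b) for smooth $\hat U$. The general case follows by approximation, since pull-back by the submersion $\Phi$ is continuous on distributions. Items (c) and (d) are Taylor expansions.
\end{proof}

\begin{defi}[Oscillation time]\label{def:P}
Fix an open set $\Omega'\Subset\Omega$ and let $d(z)\coloneqq\min\{1,\mathrm{dist}(z,\W\setminus\Omega')\}$. For $z\in\Omega'$ and $a\in(0,1]$, let $T(z,a)$ be the supremum of those $\tau\in(0,1]$ for which the box $z\cdot\exp(M_{u(z),a,\tau}Q)$ is contained in $\Omega'$ and $|u-u(z)|\le a$ on it. We say that $(P_\beta)$ holds in $\Omega'$ if there is $c>0$ such that
\[
T(z,a)\ge c\,d(z)\,a^\beta,\qquad\forall z\in\Omega',\ \forall a\in(0,1].
\]
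\end{defi}

The boxes have diameter $O(\tau)$. Thus $u\in C^\alpha_\loc(\Omega)$ satisfies $(P_\beta)$ for every $\beta\ge1/\alpha$.

\subsection{Entropy production}\label{sub:production}

\begin{prop}\label{prop:production}
Assume that $(P_\beta)$ holds in $\Omega'$, with $\mu-1<\beta\le2$.
\begin{itemize}
\item[(a)] If $\beta<2$, then $u$ is isentropic in $\Omega'$.
\item[(b)] If $\beta=2$, there is $\nu\in L^\infty_\loc(\Omega')$ such that $\langle m,\psi\rangle=\int\nu(z)\psi(z,u(z))\,dz$ for every $\psi\in C^\infty_c(\Omega'\times\R)$.
\end{itemize}
\end{prop}

\begin{proof}
Fix a compact set $K\subset\Omega'$. Let $\tau\coloneqq ca^\beta$, with $c$ so small that $T(\cdot,a)>3\tau$ on a fixed neighborhood of $K$. Then $\eps=\tau a^{1-\mu}\to0$ as $a\to0$. Let $k$ be a smooth probability density supported in the interior of $Q$. For $z\in K$ and $v\in\R$, with $M$ and $\Phi$ as in Lemma \ref{lem:rescale}, set
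\[
m^a(z,v)\coloneqq\langle m_v\circ\Phi,k\rangle .
\]
As a function of $z$, this is an average of right translates of $m_v$ by elements at distance $O(\tau)$ from the identity. The distributions $m_v$ have order at most one, locally uniformly in $v$. Hence $\iint m^a\psi\to\langle m,\psi\rangle$ for every test function $\psi$ supported in $K\times\R$.

If $u\ne v$ on $\Phi(Q)$, then $m^a(z,v)=0$. Otherwise choose $z'\in\Phi(Q)$ with $u(z')=v$. For small $a$, Lemma \ref{lem:rescale}(a) gives $\Phi(Q)\subseteq z'\cdot\exp(3MQ)$. Thus $|u-v|\le a$ on $\Phi(Q)$, and in particular at $z$. By Lemma \ref{lem:rescale}(c), on $\Phi(Q)$ we can write $(F(u)-F(v))\one_{\{u>v\}}=M\hat U$ with $\hat U$ continuous and $|\hat U|\le Ca/\tau$. We use Lemma \ref{lem:rescale}(b) and move the derivatives onto $k$. In both cases we find
\[
|m^a(z,v)|\le C\Big(\frac a\tau+1\Big)\one_{\{|u(z)-v|\le a\}} .
\]
Integrating against $\psi$ and letting $a\to0$, we obtain
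\[
|\langle m,\psi\rangle|\le C_K\Big(\lim_{a\to0}a^{2-\beta}\Big)\int|\psi(z,u(z))|\,dz .
\]
If $\beta<2$, then $m=0$, and $m_v=0$ for every $v$ by right-continuity. If $\beta=2$, we conclude by the Hahn--Banach theorem and the duality between $L^1$ and $L^\infty$.
\end{proof}

\section{The critical exponent}\label{sec:critical}

In Section \ref{sub:entire} we introduce compact classes of entire solutions of \eqref{eq:burgers}. We prove that the class corresponding to the exponent $1/4$ is empty, and we define $\alpha_*$. In Section \ref{sub:blowup} we show that $(P_\beta)$ improves as long as these classes are empty.

\subsection{Entire solutions and a Liouville theorem}\label{sub:entire}

\begin{defi}[The classes $\Cl(\beta,\beta')$]\label{def:class}
For $p\in\R$ and $r,\tau>0$ let
\[
\B(p,r,\tau)\coloneqq\big\{\tau\big(tE'(p)+rxE''(p)+r^2yE'''(p)\big):|t|,|x|,|y|\le1\big\}\subset\R^3 .
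\]
Given $1\le\beta\le\beta'$, set $\ell(r)\coloneqq\frac14\min\{r^\beta,r^{\beta'}\}$. We denote by $\Cl(\beta,\beta')$ the set of continuous weak solutions $w$ of \eqref{eq:burgers} on $\R^3$ such that $w(0)=0$, $\max_{[-1,1]^3}|w|=1$, and
\begin{equation}\label{eq:modulus}
|w(z')-w(z)|\le r\qquad\text{whenever $r>0$ and }z'-z\in\B(w(z),r,\ell(r)).
\end{equation}
\end{defi}

\begin{lem}\label{lem:compact}
Every element of $\Cl(\beta,\beta')$ belongs to $C^{1/(\beta'+2)}_\loc(\R^3)$. If $w_n\in\Cl(\beta_n,\beta'_n)$ and $(\beta_n,\beta_n')\to(\beta,\beta')$, then a subsequence of $(w_n)$ converges locally uniformly to an element of $\Cl(\beta,\beta')$.
\end{lem}

\begin{proof}
The sets $\B(0,r,\ell(r))$ exhaust $\R^3$ as $r\to\infty$. So \eqref{eq:modulus} and $w(0)=0$ give uniform local bounds. For bounded $p$ and $r\le1$, the set $\B(p,r,\tau)$ contains the ball of center $0$ and radius $c\tau r^2$. This gives uniform local H\"older bounds. All the conditions pass to locally uniform limits.
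\end{proof}

\begin{prop}\label{prop:liouville}
The class $\Cl(2,2)$ is empty.
\end{prop}

\begin{proof}
Suppose $w\in\Cl(2,2)$, and apply Section \ref{sec:boxes} with $F=E$ and $\mu=5/2$. For bounded $p$ and $a\le1$ we have $M_{p,a,\tau}Q\subseteq\B(p,a,C\tau)$. Hence $(P_2)$ holds in every bounded open set. Let $\nu\in L^\infty_\loc(\R^3)$ be given by Proposition \ref{prop:production}(b). With $\chi=\one_{\{w>v\}}$ we have $m=-\partial_v(\nu\chi)$, and \eqref{eq:kinetic} becomes
\begin{equation}\label{eq:kolm}
E'(v)\cdot\nabla_z\chi=\partial_v^2(\nu\chi).
\end{equation}
It suffices to prove that $\nu=0$. In that case $w$ is isentropic, hence constant by Lemmas \ref{lem:broad} and \ref{lem:half}, which contradicts its normalization.

\textbf{First step: Lebesgue points.} Let $\B_r(z)\coloneqq z+\B(w(z),r,r^2/4)$. These sets increase with $r$, shrink to $z$ as $r\to0$, and have volume $cr^9$. If $\B_r(z)$ meets $\B_r(z')$, then $|w(z)-w(z')|\le2r$ by \eqref{eq:modulus}. Taylor's formula for $E$ then gives $\B(w(z'),r,\tau)\subseteq\B(w(z),r,5\tau)$, whence $\B_r(z')\subseteq\B_{4r}(z)$. So the Vitali covering lemma, the weak maximal inequality and the Lebesgue differentiation theorem hold for this family, see \cite[Chapter I]{Ste93}. If $\nu\ne0$, there is a point $z_0$ with $\nu_0\coloneqq\nu(z_0)\ne0$ such that the mean of $|\nu-\nu_0|$ on $\B_r(z_0)$ tends to $0$ as $r\to0$.

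\textbf{Second step: blow-up.} Let $p_0\coloneqq w(z_0)$, and define
\[
D_\varrho(t,x,y)\coloneqq\varrho^2\big(tE'(p_0)+\varrho xE''(p_0)+\varrho^2yE'''(p_0)\big),\qquad w_\varrho(\zeta)\coloneqq\frac{w(z_0+D_\varrho\zeta)-p_0}\varrho .
\]
We have $D_\varrho E'(p)=\varrho^2E'(p_0+\varrho p)$, and $D_\varrho$ maps $\B(p,r,\tau)$ onto $\B(p_0+\varrho p,\varrho r,\varrho^2\tau)$. Therefore $w_\varrho$ satisfies \eqref{eq:modulus} with $\ell(r)=r^2/4$. It also satisfies \eqref{eq:kolm} with coefficient $\nu(z_0+D_\varrho\,\cdot)$, which tends to $\nu_0$ in $L^1_\loc$. As in Lemma \ref{lem:compact}, along a sequence $\varrho\to0$ the functions $w_\varrho$ converge locally uniformly to some $\bar w$. Then $\bar\chi\coloneqq\one_{\{\bar w>v\}}$ solves the Kolmogorov equation
\[
E'(v)\cdot\nabla_z\bar\chi=\nu_0\,\partial_v^2\bar\chi .
\]

\textbf{Third step: energy estimate.} Let $\bar\chi_\delta$ be a mollification of $\bar\chi$ in the variable $z$ only. It solves the same equation, and so $\partial_v^2\bar\chi_\delta$ is locally bounded. We multiply the equation by $\psi\bar\chi_\delta$, with $0\le\psi\in C_c^\infty(\R^4)$, and integrate by parts:
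\[
\nu_0\iint\psi\,|\partial_v\bar\chi_\delta|^2=\frac12\iint\bar\chi_\delta^2\,\big(\nu_0\,\partial_v^2\psi+E'(v)\cdot\nabla_z\psi\big).
\]
The right-hand side is bounded uniformly in $\delta$. Hence $\partial_v\bar\chi\in L^2_\loc$. But $\partial_v\bar\chi$ is a nonzero measure concentrated on the graph of $\bar w$, which is a null set. This contradiction shows that $\nu=0$.
\end{proof}

\begin{defi}[Critical exponent]\label{def:critical}
We set
\[
\beta_*\coloneqq\inf\{\beta\ge2:\Cl(\beta,\beta)\ne\emptyset\},\qquad\alpha_*\coloneqq\frac1{\beta_*+2},
\]
with $\beta_*=\infty$ and $\alpha_*=0$ if all these classes are empty.
\end{defi}

By Lemma \ref{lem:compact} the infimum is attained whenever it is finite. Proposition \ref{prop:liouville} therefore gives
\begin{equation}\label{eq:strict}
\beta_*>2,\qquad\text{that is,}\qquad\alpha_*<1/4 .
\end{equation}

\subsection{Rigidity above the critical exponent}\label{sub:blowup}

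We say that $u$ satisfies the \emph{spanning condition} if $F'(v),F''(v),F'''(v)$ span $\w$ for every value $v$ of $u$.

\begin{prop}\label{prop:blowup}
Let $u\in C^\alpha_\loc(\Omega)$ solve \eqref{eq:bal}, and let $\mu-1<\beta<\beta'$. Assume that $(P_{\beta'})$ holds in $\Omega'$ and that $(P_\beta)$ fails there.
\begin{itemize}
\item[(a)] If $\alpha(\beta+\mu)\ge1$, or if the spanning condition holds, then $\Cl(\beta,\beta')\ne\emptyset$.
\item[(b)] Necessarily $\alpha(\beta+2)<1$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{First step: choice of points and scales.} Set
\[
q_n(a)\coloneqq a^\beta\min\{1,na\}^{\beta'-\beta},\qquad c_n\coloneqq\inf_{z\in\Omega',\,0<a\le1}\frac{T(z,a)}{d(z)\,q_n(a)} .
\]
We have $c_n>0$ by $(P_{\beta'})$, and $c_n\to0$ because $(P_\beta)$ fails. Choose $(z_n,a_n)$ with
\[
\tau_n\coloneqq T(z_n,a_n)\le2c_n\,d(z_n)\,q_n(a_n).
\]
Then $\tau_n=o(d(z_n)a_n^\beta)$, and $(P_{\beta'})$ forces $a_n\to0$. In particular $\tau_na_n^{1-\mu}\to0$ and $\tau_n/a_n\to0$. Since $q_n(ra)\ge q_n(a)\min\{r^\beta,r^{\beta'}\}$, the definition of $c_n$ gives
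\begin{equation}\label{eq:selection}
T(z,ra_n)\ge\tau_n\ell(r)\qquad\text{whenever }d(z)\ge d(z_n)/2\text{ and }ra_n\le1 .
\end{equation}

\textbf{Second step: compactness.} Define
\[
M_n\coloneqq M_{u(z_n),a_n,\tau_n},\qquad\Phi_n(\zeta)\coloneqq z_n\cdot\exp(M_n\zeta),\qquad w_n\coloneqq\frac{u\circ\Phi_n-u(z_n)}{a_n}.
\]
For $\zeta$ in a bounded set, $\Phi_n(\zeta)$ is at distance $o(d(z_n))$ from $z_n$. So $w_n$ is defined there for large $n$, and \eqref{eq:selection} applies at $z=\Phi_n(\zeta)$. We have $w_n(0)=0$, and the maximality of $T(z_n,a_n)$ gives $\max_Q|w_n|=1$.

Fix $r>0$, and let $\zeta$ and $w_n(\zeta)$ range in bounded sets. By \eqref{eq:selection} and items (a) and (d) of Lemma \ref{lem:rescale}, for large $n$ we have
\begin{equation}\label{eq:wn}
|w_n(\zeta+\xi)-w_n(\zeta)|\le r,\qquad\forall\xi\in\B(w_n(\zeta),r,\ell(r))\times\{|e|\le\tfrac14\ell(r)r^\mu\}.
\end{equation}
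Taking $\zeta=0$ and $r$ large, we see that $(w_n)$ is locally bounded. Taking then $r$ small, we see that it is locally equicontinuous. A subsequence thus converges locally uniformly on $\R^3\times\w$ to a continuous function $w$, which inherits \eqref{eq:wn} and the normalization.

By items (b) and (c) of Lemma \ref{lem:rescale}, equation \eqref{eq:bal} pulls back to
\[
\sum_iZ_i\hat U_n^i=\frac{\tau_n}{a_n}\,\omega\circ\Phi_n,\qquad\hat U_n=\big(E(w_n),o(1)\big),
\]
where $Z_i\to\partial_{\zeta_i}$ in $C^1_\loc$. Hence $w$ solves \eqref{eq:burgers} in the variables $(t,x,y)$.

\textbf{Third step: the redundant variables.} For bounded $\zeta$ and $e$, the points $\Phi_n(\zeta)$ and $\Phi_n(\zeta+(0,e))$ are at distance $O(a_n^\mu\tau_n)$, by Lemma \ref{lem:rescale}(a). The H\"older continuity of $u$ gives
\[
|w_n(\zeta+(0,e))-w_n(\zeta)|\le Ca_n^{-1}(a_n^\mu\tau_n)^\alpha=o\big(a_n^{\alpha(\beta+\mu)-1}\big).
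\]
So $w$ is independent of $e$ if $\alpha(\beta+\mu)\ge1$. Under the spanning condition, $M_n(0,e)=M_n(\xi_n,0)$ for some $\xi_n\in\R^3$ with $|\xi_n|=O(a_n^{\mu-2})$. Since $w_n(\zeta)$ depends only on $M_n\zeta$, the limit is again independent of $e$. In both cases $w\in\Cl(\beta,\beta')$, and (a) is proved.

If $\alpha(\beta+2)\ge1$, the same estimate with $a_n^2$ in place of $a_n^\mu$ shows that $w$ is independent of both $y$ and $e$. Then $w$ is constant by Theorem \ref{thm:daf}, which contradicts its normalization. This proves (b).
\end{proof}

\begin{theorem}\label{thm:rigid}
Let $u\in C^\alpha_\loc(\Omega)$ solve \eqref{eq:bal}, with $\alpha>\alpha_*$. Assume that $\alpha>1/5$ or that the spanning condition holds. Then $u$ is isentropic and broad*.
\end{theorem}

\begin{proof}
If $\alpha>1/5$, choose $\mu\in(2,3)$ with $\alpha(2+\mu)>1$. Otherwise take $\mu=5/2$. Fix $\Omega'\Subset\Omega$ and let $\beta_1\coloneqq\max\{2,1/\alpha-2\}$. By \eqref{eq:strict} and the hypothesis, $\beta_1<\beta_*$. Property $(P_{\beta'})$ holds for large $\beta'$, and $\alpha(\beta_1+2)\ge1$. So $(P_{\beta_1})$ holds by Proposition \ref{prop:blowup}(b).

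The class $\Cl(\beta,\beta)$ is empty for every $\beta\in[2,\beta_1]$. By Lemma \ref{lem:compact} there is $\delta>0$ such that
\[
\Cl(\beta,\beta')=\emptyset\qquad\text{whenever }2-\delta\le\beta<\beta'\le\beta_1\text{ and }\beta'-\beta\le\delta .
\]
We reduce $\delta$ so that $2-\delta>\mu-1$ and, if $\alpha>1/5$, so that $\alpha(2-\delta+\mu)\ge1$. Finitely many applications of Proposition \ref{prop:blowup}(a) now lead from $(P_{\beta_1})$ to $(P_{2-\delta})$. We conclude by Proposition \ref{prop:production}(a) and Lemma \ref{lem:broad}.
\end{proof}

\section{Construction of H\"older solutions}\label{sec:construction}

In this section $\W=\R^3$ and $F(v)=(v,f(v))$, with $f\in C^\infty(\R;\R^2)$. We assume that $f''$ and $f'''$ are linearly independent on a compact interval $J$, and hence on a compact neighborhood $J'$ of $J$. Our goal is the following statement.

\begin{prop}\label{prop:flex}
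There are an absolute constant $\alpha_0>0$ and a constant $s_*=s_*(F,J)>0$ with the following property. Let $V\in C^1(\R^3;\R^3)$ be bounded with bounded derivative, and assume that
\[
V=F(c)+\tfrac12sF''(c)+\tfrac16\kappa F'''(c),\qquad c\in J,\quad0\le s\le s_*,\quad|\kappa|\le\tfrac1{16}s^{3/2},
\]
for some functions $c,s,\kappa$. Then there is a bounded $u\in C^{\alpha_0}(\R^3)$ such that:
\begin{itemize}
\item[(a)] $\dv F(u)=\dv V$;
\item[(b)] $|u-c|\le C\sqrt s$;
\item[(c)] $\displaystyle\limsup_{z\to z_0}\frac{|u(z)-u(z_0)|}{|z-z_0|^{1/5}}>0$ at every point $z_0$ with $s(z_0)>0$.
\end{itemize}
For $F=E$ one can take $s_*=\infty$.
\end{prop}

One may think of $c$, $s$ and $\kappa$ as the mean, the variance and the third central moment of the local values of $u$. We shall drive $s$ and $\kappa$ to zero by adding divergence-free oscillations to $V$. Section \ref{sub:coord} fixes coordinates, Section \ref{sub:loops} contains the finite-dimensional geometry, and Section \ref{sub:iteration} carries out the iteration.

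\subsection{Coordinates near the flux curve}\label{sub:coord}
Let $a>0$. Every $V\in\R^3$ with $V_1\in J'$ can be written uniquely as
\[
V=F(aw)+\tfrac12a^2sF''(aw)+\tfrac16a^3\kappa F'''(aw),\qquad aw=V_1 .
\]
We set $N_a(V)\coloneqq(w,s,\kappa)$. For $c\in J'$, let $L_{c,a}$ be the matrix with columns $aF'(c)$, $\frac12a^2F''(c)$, $\frac16a^3F'''(c)$, and let $A_{c,a}(p)\coloneqq F(c)+L_{c,a}p$. We also define a diffeomorphism of $\R^3$ by
\[
\Xi(w,s,\kappa)\coloneqq(w,\ w^2+s,\ w^3+3ws+\kappa).
\]
Under $\Xi$, the translation of the first variable by $w$ corresponds to the affine map
\[
\Gamma_w(p)\coloneqq(p_1+w,\ p_2+2wp_1+w^2,\ p_3+3wp_2+3w^2p_1+w^3).
\]
For $|w|\le R$, Taylor's formula gives
\begin{gather}
A_{c,a}^{-1}V=\Xi(w,s,\kappa)+O\big(a(1+|s|+|\kappa|)\big)\qquad\text{if }N_a(V)=(c/a+w,s,\kappa),\label{eq:chart}\\
L_{c,a}^{-1}L_{c+aw,a}=D\Gamma_w+O(a).\notag
\end{gather}
There is no error in the first component of \eqref{eq:chart}. The errors depend on $F$, $J'$ and $R$, and they vanish when $F=E$. For small $a$, formula \eqref{eq:chart} also shows that $(s,\kappa)$ is bounded whenever $A_{c,a}^{-1}V$ is, and the second formula yields
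\begin{equation}\label{eq:frames}
\|L_{c,a}^{-1}L_{c',a'}\|\le C(R)\qquad\text{if }|c-c'|\le Ra\text{ and }a'\le a .
\end{equation}

In the rest of this section $C$ denotes absolute constants. A large absolute constant $K$ will be fixed below. After that we take $a\le a_*(F,J)$, with $a_*$ so small that all the terms $O(a)$ that occur are at most $1/K$. When $F=E$, no restriction on $a$ is needed.

For a $C^1$ field $V$ with $V_1\in J'$ we set
\[
[V]_a\coloneqq\sup_{z\in\R^3}\big\|L_{V_1(z),a}^{-1}\,DV(z)\,L_{V_1(z),a}\big\| .
\]
The divergence of a matrix field is taken row by row. If $\Theta$ is skew-symmetric, then $\dv\Theta$ is divergence-free.

\subsection{A tube with saddle-shaped boundary}\label{sub:loops}
Let
\[
g(w,s,\kappa)\coloneqq(s-4)^2+\kappa^2,\qquad\tilde g\coloneqq g\circ\Xi^{-1}.
\]

\begin{lem}\label{lem:loops}
There are finitely many open sets $O_1,\dots,O_I\subset\Xi(\{|w|<2,\ s>10/3,\ g<2\})$, unit vectors $\xi_i$, functions $\psi_i\in C_c^\infty(O_i)$, and smooth fields $e_i,n_i\colon O_i\to\xi_i^\perp$ such that the following facts hold.
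\begin{itemize}
\item[(a)] On each $O_i$, the first coordinate ranges in an interval of length less than $1$.
\item[(b)] $\sum_i\psi_i^2\ge1$ on the compact set $\Sigma\coloneqq\Xi(\{0\le w\le1,\ g=1,\ s\ge7/2\})$.
\item[(c)] For $\rho\in(0,1]$, let $b_i^1\coloneqq\rho\psi_ie_i$ and $b_i^2\coloneqq\rho^2\psi_i^2n_i$. Then, for all $p$ and $\vartheta$,
\[
\tilde g\big(p+b_i^1(p)\cos\vartheta+b_i^2(p)\cos2\vartheta\big)\le\tilde g(p)-\rho^2\psi_i(p)^2+C\rho^3 .
\]
\end{itemize}
\end{lem}

\begin{proof}
We claim that at every $p\in\Sigma$ there is a vector $e$ with $D\tilde g(p)e=0$ and $D^2\tilde g(p)(e,e)<0$. Since $\tilde g$ is invariant under the affine maps $\Gamma_w$, we may assume $p=(0,s,\kappa)$. Write $\sigma\coloneqq s-4\in[-1/2,1]$, so that $\sigma^2+\kappa^2=1$, and take $e\coloneqq(1,\kappa,2s+4)$. Then
\[
\Xi^{-1}(p+te)=\big(t,\ s+\kappa t-t^2,\ \kappa-\sigma t-3\kappa t^2+2t^3\big),
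\]
and therefore
\[
\tilde g(p+te)=1+(6\sigma^2-2\sigma-5)\,t^2+O(t^3).
\]
The coefficient of $t^2$ is at most $-1$ for $\sigma\in[-1/2,1]$. The claim follows.

Since $D\tilde g(p)\ne0$, we can choose $n$ with $D\tilde g(p)n=1$. Let $\xi$ be a unit vector orthogonal to $e$ and $n$. Near $p$, the plane $\xi^\perp$ remains transversal to the level sets of $\tilde g$. So on a small neighborhood of $p$ there are smooth fields $e,n$ with values in $\xi^\perp$ such that
\[
D\tilde g\,e=0,\qquad D^2\tilde g(e,e)=-4,\qquad D\tilde g\,n=1 .
\]
Cover $\Sigma$ by finitely many such neighborhoods, small enough for (a), and choose the functions $\psi_i$ so that (b) holds. With $r\coloneqq\rho\psi_i(p)$, the left-hand side in (c) equals
\[
\tilde g(p)+r^2\cos2\vartheta-2r^2\cos^2\vartheta+O(|r|^3)=\tilde g(p)-r^2+O(|r|^3).\qedhere
\]
\end{proof}

We define $h_i(w,s,\kappa)\coloneqq\sum_{j\in\mathbb Z}\psi_i(\Xi(w-j,s,\kappa))^2$. These functions are Lipschitz and periodic in $w$, and $H\coloneqq\sum_ih_i\ge1$ on $\{g=1,\ s\ge7/2\}$.

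\subsection{The iteration}\label{sub:iteration}
In the next two lemmas, $V$ is a $C^1$ field on $\R^3$ with $[V]_a\le\Lambda$, whose first component takes values in $J'$ at distance at least $Ca$ from the endpoints. We write $(w,s,\kappa)=N_a(V)$.

\begin{lem}[One corrugation]\label{lem:corr}
Let $i\in\{1,\dots,I\}$, let $\rho\in(0,1]$, and let $K\ge\rho^{-3}$ be large enough. There is a smooth skew-symmetric matrix field $\Theta$ such that $V'\coloneqq V+\dv\Theta$ has the following properties.
\begin{itemize}
\item[(a)] $V'=V$ at the points where $s\le13/4$, and $|N_a(V')-N_a(V)|\le C\rho$ everywhere.
\item[(b)] $g(N_aV')\le g(N_aV)-\rho^2h_i(N_aV)+C\rho^3$.
\item[(c)] $[V']_a\le CK\Lambda$.
\item[(d)] $\|L_{V_1,a}^{-1}\,\Theta\,L_{V_1,a}^{-T}\|\le C/(K\Lambda)$.
\end{itemize}
\end{lem}

\begin{proof}
We drop the index $i$ and set $\lambda\coloneqq K\Lambda$. For each integer $j$ such that $|V_1/a-j|<2$ somewhere, let
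\[
L_j\coloneqq L_{ja,a},\qquad P_j(\zeta)\coloneqq A_{ja,a}^{-1}V(L_j\zeta).
\]
The first component of $P_j$ is $V_1/a-j$. By \eqref{eq:frames}, we have $|DP_j|\le C\Lambda$ wherever this component lies in $[-3,3]$. Hence, for $k=1,2$, the maps $b^k\circ P_j$ are $C\Lambda$-Lipschitz on $\R^3$. Let $B_j^k$ be their mollifications at scale $1/\lambda$. They take values in $\xi^\perp$ and satisfy
\[
|B_j^k-b^k\circ P_j|\le C/K,\qquad|DB_j^k|\le C\Lambda,\qquad|D^2B_j^k|\le C\Lambda\lambda .
\]
Within distance $1/\lambda$ of a point where $P_j\in\supp\psi$, the map $P_j$ changes by at most $C/K$. So, for large $K$, the support of $B_j^k$ is contained in $\{P_j\in O\}$. The sets $U_j\coloneqq L_j\{P_j\in O\}$ are pairwise disjoint by Lemma \ref{lem:loops}(a). Define
\[
\Theta_j(\zeta)\coloneqq\sum_{k=1}^2\big(B_j^k\otimes\xi-\xi\otimes B_j^k\big)\frac{\sin(k\lambda\,\xi\cdot\zeta)}{k\lambda},\qquad\Theta(z)\coloneqq\sum_jL_j\,\Theta_j(L_j^{-1}z)\,L_j^T .
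\]
On $U_j$, the field $V'$ is represented in the $j$-th chart by
\[
P_j'=P_j+\dv\Theta_j=P_j+b^1(P_j)\cos(\lambda\xi\cdot\zeta)+b^2(P_j)\cos(2\lambda\xi\cdot\zeta)+O(1/K),
\]
and $|DP_j'|\le C\lambda$. There, by \eqref{eq:chart}, $N_aV$ and $N_aV'$ differ by $O(1/K)$ from $(j,0,0)+\Xi^{-1}P_j$ and $(j,0,0)+\Xi^{-1}P_j'$, respectively. In particular $s>13/4$ on $U_j$, and $h(N_aV)=\psi(P_j)^2+O(1/K)$. Since $1/K\le\rho^3$, items (a) and (b) on $U_j$ follow from Lemma \ref{lem:loops}(c). Items (c) and (d) follow from \eqref{eq:frames} and $|\Theta_j|\le C/\lambda$.

Outside $\bigcup_jU_j$ we have $\Theta=0$, $V'=V$ and $DV'=DV$. Also $h(N_aV)=0$ there, by \eqref{eq:chart} and because $\supp\psi$ is a compact subset of $O$.
\end{proof}

\begin{lem}[One stage]\label{lem:stage}
There is an absolute constant $\theta\in(0,1)$, with $\theta^2\ge13/16$, such that for every large $K$ the following holds. There is a smooth skew-symmetric $\Theta$ for which $V^+\coloneqq V+\dv\Theta$ satisfies:
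\begin{itemize}
\item[(a)] $V^+=V$ at the points where $s\le13/4$, and $|V_1^+-V_1|\le Ca$ everywhere;
\item[(b)] $g(N_{\theta a}V^+)\le1$ at every point where $g(N_aV)\le1$;
\item[(c)] $[V^+]_{\theta a}\le K_0\Lambda$, where $K_0\coloneqq2(CK)^I$;
\item[(d)] $\|L_{V_1,a}^{-1}\,\Theta\,L_{V_1,a}^{-T}\|\le C/(K\Lambda)$.
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:corr} successively for $i=1,\dots,I$, with a small $\rho$ to be chosen, and set $\theta\coloneqq\exp(-\rho^2/30)$. Items (a) and (d) follow at once, using \eqref{eq:frames} for the latter. Item (c) follows since $[\,\cdot\,]_{\theta a}\le\theta^{-2}[\,\cdot\,]_a$.

To prove (b), fix a point with $g(N_aV)\le1$. Along the $I$ steps, $N_a$ moves by $O(\rho)$. Since the functions $h_i$ are Lipschitz,
\[
g(N_aV^+)\le g(N_aV)-\rho^2H(N_aV)+C\rho^3 .
\]
Passing from $N_a$ to $N_{\theta a}$ multiplies $s$ by $\theta^{-2}$ and $\kappa$ by $\theta^{-3}$. With $S\coloneqq4s(s-4)+6\kappa^2$ we thus obtain
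\begin{equation}\label{eq:gain}
g(N_{\theta a}V^+)\le\Big(g-\rho^2\big(H-\tfrac1{30}S\big)\Big)(N_aV)+C\rho^3 .
\end{equation}
On $\{g=1,\ s\ge7/2\}$ we have $H\ge1$ and $S\le26$. On $\{g=1,\ s\le7/2\}$ we have $H\ge0$ and $S\le-7+9/2<0$. So $H-S/30>0$ on $\{g=1\}$. By periodicity and compactness, there is $\delta>0$ such that $H-S/30\ge\delta$ on $\{1-\delta\le g\le1\}$. There the right-hand side of \eqref{eq:gain} is at most $1-\delta\rho^2+C\rho^3$. On $\{g\le1-\delta\}$ it is at most $1-\delta+C\rho^2$. Both bounds are less than $1$ when $\rho$ is a small absolute constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flex}]
Choose $a_0$ with $s\le\frac{13}4a_0^2$ on $\R^3$. By taking $s_*$ small we can assume that $a_0\le a_*$, and that $Ca_0/(1-\theta)$ is smaller than the distance from $J$ to the endpoints of $J'$. For $F=E$ we simply take $J'$ large. Set $V^0\coloneqq V$, $a_q\coloneqq\theta^qa_0$ and $\Lambda_q\coloneqq K_0^q\Lambda_0$, where $\Lambda_0\coloneqq1+[V]_{a_0}$. By Lemma \ref{lem:stage} we obtain fields
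\[
V^{q+1}=V^q+\dv\Theta^q,\qquad[V^q]_{a_q}\le\Lambda_q,\qquad|V_1^{q+1}-V_1^q|\le Ca_q .
\]

\textbf{First step: convergence.} Fix a point $z$. The value $V(z)$ is unchanged as long as $s(z)\le\frac{13}4a_q^2$. At the first index $q$ for which this inequality fails, we have
\[
\frac{13}4<\frac{s(z)}{a_q^2}\le\frac{13}{4\theta^2}\le4,\qquad\frac{|\kappa(z)|}{a_q^3}\le\frac12 .
\]
So $g(N_{a_q}V^q(z))\le\frac9{16}+\frac14<1$. By Lemma \ref{lem:stage}(b), we have $g(N_{a_k}V^k(z))\le1$ for all $k\ge q$.

In all cases the last two components of $N_{a_q}V^q$ are bounded. Therefore $V_1^q$ converges uniformly to a function $u$, and $V^q\to F(u)$ uniformly. Since $\dv V^q=\dv V$, item (a) holds. Item (b) holds because $V(z)$ changes only at stages with $a_q\le\sqrt{s(z)}$.

\textbf{Second step: H\"older continuity.} The bound on $[V^q]_{a_q}$ gives $|\nabla V_1^q|\le C'\Lambda_qa_q^{-2}$, where $C'$ may depend on the data. Hence, for every $q$,
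\[
|u(z)-u(z')|\le C'\theta^q+C'(K_0\theta^{-2})^q|z-z'| .
\]
Choosing $q$ with $(\theta^3/K_0)^q$ comparable to $|z-z'|$, we get $u\in C^{\alpha_0}$ with
\[
\alpha_0\coloneqq\frac{\log(1/\theta)}{\log(K_0/\theta^3)} .
\]

\textbf{Third step: roughness.} Let $s(z_0)>0$, and take $q$ so large that $g(N_{a_q}V^q(z_0))\le1$. Write $\bar c\coloneqq V_1^q(z_0)$, $A\coloneqq A_{\bar c,a_q}$ and $L\coloneqq L_{\bar c,a_q}$, and set
\[
P(\zeta)\coloneqq A^{-1}V^q(z_0+L\zeta),\qquad P^\infty(\zeta)\coloneqq A^{-1}F(u(z_0+L\zeta)).
\]
Then $P_1(0)=0$ and $P_2(0)\ge3$. For a small absolute $\delta>0$, on the ball $\{|\zeta|\le\delta/\Lambda_q\}$ we have $|P-P(0)|\le C\delta\le1/4$.

On this ball, all the functions $V_1^k$ with $k\ge q$ stay within $Ca_q/(1-\theta)$ of $\bar c$. By Lemma \ref{lem:stage}(d) and \eqref{eq:frames}, there we have $P^\infty-P=\dv\hat\Theta$ with
\[
|\hat\Theta|\le\sum_{k\ge q}\frac C{K\Lambda_k}\le\frac C{K\Lambda_q},
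\]
where $C$ does not depend on $K$. We average against a standard mollifier supported in the ball. The mean of $P^\infty-P$ is then at most $C/(K\delta)$. We now fix $K$ so large that this number is at most $1/4$.

Let $w\coloneqq(u(z_0+L\zeta)-\bar c)/a_q$. By \eqref{eq:chart}, $P^\infty=(w,w^2,w^3)+O(a_q)$. For large $q$, the mean of $w$ thus lies in $[-1/2,1/2]$, and the mean of $w^2$ is at least $9/4$. So $w$ has variance at least $2$. Consequently there is a point $z$ with
\[
|u(z)-u(z_0)|\ge a_q,\qquad|z-z_0|\le C'a_q/\Lambda_q\le C'a_q^5 ,
\]
where we used $K_0\ge2\ge\theta^{-4}$. This proves (c).
\end{proof}

\section{Proofs of the main theorems and applications}\label{sec:proofs}

We first deduce Theorem \ref{thm:C} from Proposition \ref{prop:flex}. This gives $\alpha_*>0$, and the other two theorems then follow from Theorem \ref{thm:rigid}.

\subsection{Main theorems}

\begin{proof}[Proof of Theorem \ref{thm:C}]
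(a) Apply Proposition \ref{prop:flex} to the constant field $V=E(0)+\frac12E''(0)$. We get a solution $u\in C^{\alpha_0}(\R^3)$ of \eqref{eq:burgers} that is not pointwise $1/3$-H\"older at any point. By Lemma \ref{lem:half}, it is broad* on no nonempty open set. In $\E$, intrinsic differentiability at $z_0$ implies $|u(z)-u(z_0)|\le C|z-z_0|^{1/3}$ near $z_0$. So $u$ is nowhere intrinsically differentiable.

Let now $\pi\colon\G\to\E$ be as in the statement. Normalize the generator of $\LL$ so that $\pi_*X_1=X_1$, and set $\varphi\coloneqq u\circ\pi|_\W$. For horizontal $Y\in\w$ we have $\pi_*Y=\lambda_YX_2$ for some $\lambda_Y\in\R$, and so $\pi_*F_Y=\lambda_YE$. Pulling back \eqref{eq:burgers} by the submersion $\pi|_\W$ gives $\dv F_Y(\varphi)=0$. In every horizontal basis of $\w$ some element $Y$ has $\lambda_Y\ne0$, and $\pi|_\W$ is open. If $\varphi$ were broad* on an open set, projecting the curves associated with this $Y$ would show that $u$ is broad* on an open set.

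(b) By the method of characteristics, there are $T_1>0$ and a $C^1$ solution $\bar u$ of \eqref{eq:burgers} on $[-T_1,T_1]\times\R^2$ with datum $u_0$, bounded together with its gradient. Fix a smooth function $\vartheta\colon\R\to[-T_1,T_1]$ with bounded derivatives and with $\vartheta(t)=t$ on $[0,T_1/2]$. Set $b\coloneqq1-\vartheta'$ on $[0,\infty)$ and $b\coloneqq0$ on $(-\infty,0]$.

Given $t_0\in(0,T_1/2)$, let $\sigma$ be a smooth function that vanishes for $t\le t_0$, is positive for $t>t_0$, and equals a constant $\sigma_0$ for $t\ge T_1/2$. Define
\begin{gather*}
c(t,x,y)\coloneqq\bar u\Big(\vartheta(t),\ x,\ y-\frac12\int_0^t\sigma\Big),\\
V\coloneqq E(c)+\frac{\sigma(t)}2E''(c)-b(t)\Big(0,\frac{c^2}2,\frac{c^3}6\Big).
\end{gather*}
Since $E''(c)=(0,1,c)$, the chain rule gives $\dv V=0$ for $t>0$. The coordinates of $V$ satisfy $(s,\kappa)=(\sigma,0)+O(|b|)$, with a constant that depends only on $\|u_0\|_\infty$. Moreover $b\ne0$ only where $\sigma=\sigma_0$. So, for large $\sigma_0$, the hypotheses of Proposition \ref{prop:flex} hold and $s>0$ exactly on $\{t>t_0\}$.

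The resulting function solves \eqref{eq:burgers} for $t>0$ and equals $\bar u$ for $0\le t\le t_0$. It is differentiable at no point with $t>t_0$. Different values of $t_0$ thus give different solutions.

(c) Choose a linear map $\pi\colon\R^d\to\R^2$ such that $\pi f''(v_0)$ and $\pi f'''(v_0)$ are linearly independent, and let $F(v)\coloneqq(v,\pi f(v))$. Take $\sigma$ as above, with $\sigma\le s_*$. The field $V\coloneqq F(v_0)+\frac12\sigma(t)F''(v_0)$ is divergence-free, because $F''$ has zero first component. If $u$ is given by Proposition \ref{prop:flex}, then $u(t,\pi x)$ solves \eqref{eq:cl}. It equals $v_0$ for $t\le t_0$ and is nowhere differentiable for $t>t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We have $\alpha_*<1/4$ by \eqref{eq:strict}. The spanning condition holds for $F=E$. Theorem \ref{thm:rigid} and Theorem \ref{thm:C}(a) therefore give $\alpha_*\ge\alpha_0>0$. In particular $\beta_*$ is finite and $\Cl(\beta_*,\beta_*)\ne\emptyset$.

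(a)$\Rightarrow$(b) is Theorem \ref{thm:rigid}. The implications (b)$\Rightarrow$(d) and (c)$\Rightarrow$(d) follow from Lemmas \ref{lem:broad} and \ref{lem:half}. For (d)$\Rightarrow$(a), note that an element of $\Cl(\beta_*,\beta_*)$ is a nonconstant entire solution, and that it belongs to $C^{\alpha_*}_\loc$ by Lemma \ref{lem:compact}.

It remains to prove (a)$\Rightarrow$(c). Every $v$ in a dense open subset of $\R$ has a neighborhood on which one of the following holds: $f''$ and $f'''$ are linearly independent; $f''$ is nonzero and has constant direction; $f''$ vanishes identically. Fix such a $v$. Since $m_v$ is supported in $\{u=v\}$, we may work near a point where $u=v$, and assume that $u$ takes values in that neighborhood.

In the first case $m_v=0$ by Theorem \ref{thm:rigid}. In the other two cases, a linear change of variables turns the equation into $\partial_tu+\partial_x\tilde f(u)=0$, with $\tilde f''\ne0$ or $\tilde f=0$. By continuity this equation holds for each fixed $y$. Hence $m_v=0$, by Theorem \ref{thm:daf} or trivially. By right-continuity, $m_v=0$ for all $v$.
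\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Theorem \ref{thm:rigid} to the fluxes of Example \ref{exa:graphs}.
\end{proof}

\subsection{Two applications}

\begin{coroll}
Let $\alpha>\max\{\alpha_*,1/5\}$, or let $d=2$ and $\alpha>\alpha_*$. A bounded weak solution $u\in C^\alpha_\loc((0,T_1)\times\R^d)$ of \eqref{eq:cl} that attains its initial datum in $L^1_\loc$ is the entropy solution. In particular, it is determined by that datum.
\end{coroll}

\begin{proof}
By Theorems \ref{thm:A} and \ref{thm:B}, $u$ is isentropic. Since $|u-v|=2(u-v)_+-(u-v)$, it satisfies all of Kru\v zkov's entropy inequalities with equality. Bounded functions satisfying these inequalities are determined by their initial data \cite{Kru70}.
\end{proof}

The second application adds a distributional criterion to the characterizations of \cite{ADDL24}, whose terminology we use. In step $4$ it relies on the fact that the exponent $1/4$ is admissible in Theorem \ref{thm:B}.

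\begin{coroll}
Let $\G=\W\cdot\LL$ have step at most $4$, with $\LL$ one-dimensional. A function $\varphi$ on an open subset of $\W$ is uniformly intrinsically differentiable if and only if it is locally $1/4$-H\"older, it is vertically broad* h\"older, and the distribution $D^\varphi\varphi$ is a continuous function.
\end{coroll}

\begin{proof}
It is proved in \cite{ADDL24} that a uniformly intrinsically differentiable function on a group of step $k$ is locally $1/k$-H\"older, is vertically broad* h\"older, and has a continuous distributional intrinsic gradient. Conversely, under the three conditions $\varphi$ is a broad* solution by Theorem \ref{thm:B}(a). By the main theorem of \cite{ADDL24}, a vertically broad* h\"older function that is a broad* solution with continuous datum is uniformly intrinsically differentiable.
\end{proof}

\end{document}
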